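# Exponentially many embedded minimal surfaces of each large genus in the three-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $g$, the round three-sphere contains more than $1.46^g$ pairwise non-isometric closed embedded minimal surfaces of genus $g$. The previous lower bound was quadratic. Our surfaces have trivial isometry group and area close to $6\pi^2$, and they satisfy Yau's conjecture $\lambda_1=2$.

## 1. Introduction

Let $\mathcal M_g$ be the set of congruence classes of closed embedded minimal surfaces of genus $g$ in the round $\mathbb S^3$. Yau [Y, Problem 96] asked for its structure. Lawson [L] showed that it is nonempty. Three lower bounds for $|\mathcal M_g|$ have been proved recently:

- $cg/\log\log g$, by Ketover [Ke];
- $\lfloor (g-1)/4\rfloor+1$, by Karpukhin, Kusner, McGrath and Stern [KKMS];
- $cg^2$, by Kapouleas and McGrath [KM].

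The last is the best bound I know of. All three count surfaces by their symmetries. To my knowledge, no closed embedded minimal surface in $\mathbb S^3$ was known to have trivial symmetry group. Such examples exist in $\mathbb R^3$ (Traizet [T]) and, with free boundary, in the ball (Platt, Schulz and Wood [PSW]). Yau's conjecture that $\lambda_1=2$ [Y, Problem 100] has been verified for several symmetric families; see [CSo, KM, Pi].

Let $\beta=1.4655\ldots$ be the real root of $\beta^3=\beta^2+1$.

**Theorem A.** *Let $0<\varepsilon<1$. For every sufficiently large $g$ there are at least $(\beta-\varepsilon)^g$ pairwise non-isometric closed embedded minimal surfaces of genus $g$ in $\mathbb S^3$, each with the following properties:*

1. *its isometry group is trivial;*
2. *its area is within $\varepsilon$ of $6\pi^2$;*
3. *$\lambda_1=2$, and the first eigenspace is spanned by the coordinate functions.*

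We join three copies of the Clifford torus by $n$ tiny Costa–Hoffman–Meeks surfaces placed along a torus knot. The genus of each neck can be chosen independently, subject to one open condition on an average.

**Theorem B.** *There are real numbers $\kappa_1,\kappa_2,\dots$, with $\kappa_1<0$, such that the following holds. Fix $K\in\mathbb N$ and $\delta>0$, and let $n$ be sufficiently large. For every word $\mathbf k\in\{1,\dots,K\}^{\mathbb Z_n}$ with*
$$\Big|\frac1n\sum_j\kappa_{k_j}\Big|\ge\delta \tag{1}$$
*there is a closed connected embedded minimal surface $S(\mathbf k)\subset\mathbb S^3$ such that:*

1. *its genus is $1+\sum_j(k_j+2)$ and its area is $6\pi^2+o(1)$;*
2. *its first Laplace eigenspace is spanned by the coordinate functions;*
3. *if $\mathbf k'$ is a rearrangement of $\mathbf k$ and $S(\mathbf k')$ is isometric to $S(\mathbf k)$, then $\mathbf k$ and $\mathbf k'$ differ by a dihedral symmetry of $\mathbb Z_n$;*
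4. *if no nontrivial dihedral symmetry fixes $\mathbf k$, then $S(\mathbf k)$ has trivial isometry group.*

The description of the sheets by singular Jacobi fields comes from linearized doubling [Ka, KM2], and the torus knot from [Ke, KM]. Related ideas are Wiygul's stackings with catenoidal necks [W], the gluing of Costa–Hoffman–Meeks surfaces in [HP], and the balancing conditions of [T, CS]. We do not use any existing gluing theorem.

**Conventions.** Constants, and the symbols $O(\cdot)$ and $o(\cdot)$ as $n\to\infty$, are uniform over all words allowed by the fixed $K,\delta$. We write $A\lesssim B$ or $A=O^*(B)$ if $|A|\le Cn^CB$. The necks will be exponentially small in $n$, so such losses are harmless.

Put $\mathbf 1=(1,1,1)$ and $E=\mathbf 1^\perp\subset\mathbb R^3$. Let $\Pi$ be the orthogonal projection onto $E$, and let
$$e=(1,0,-1)/\sqrt2,\qquad f=(1,-2,1)/\sqrt6 .$$

## 2. The necks

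We use the following known results.

**(a)** [HM] For each $k\ge1$, the Costa–Hoffman–Meeks surface $M_k\subset\mathbb R^3$ is a properly embedded minimal surface of genus $k$ and finite total curvature, with three horizontal ends. The middle end is planar and the other two are catenoidal. A half-turn about a horizontal line preserves $M_k$ and exchanges the catenoidal ends.

**(b)** [N, Mo] The bounded Jacobi fields of $M_k$ form a four-dimensional space. They are generated by the translations and by rotation about the vertical axis.

**(c)** [PR] By (b), the properly embedded minimal surfaces near $M_k$ with the same topology and horizontal ends form a six-dimensional real analytic manifold. Its tangent space consists of the Jacobi fields of at most logarithmic growth.

Outside a fixed cylinder $\{r\le R\}$, each of these surfaces consists of three graphs $u_1>u_2>u_3$, with
$$(u_1,u_2,u_3)=a\log r+b+O(1/r).$$
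This expansion may be differentiated in space and in the parameters. The vertical flux formula gives $a\in E$. We call the part in $\{r\le R\}$ the *core*. Scale $M_k$ so that $a=e$.

By (b) and (c), the map $a$ is a submersion at $M_k$, and its fibres are locally the orbits of the four motions in (b). Hence
$$h_k(a):=\Pi b$$
is a well-defined smooth function of $a$ near $e$. Green's formula for two Jacobi fields, with vertical displacements asymptotic to $A\log r+B$ and $A'\log r+B'$, gives $A\cdot B'=A'\cdot B$. Thus $Dh_k$ is symmetric.

Scaling gives $h_k(sa)=s\,h_k(a)-(s\log s)\,a$. The half-turn shows that $h_k$ commutes with the reflection $e\mapsto e$, $f\mapsto-f$. So there are numbers $\eta_k,\kappa_k$ with
$$h_k(e)=\eta_ke,\qquad Dh_k(e)e=(\eta_k-1)e,\qquad Dh_k(e)f=(\eta_k+\kappa_k)f. \tag{2}$$
This defines the $\kappa_k$ of Theorem B. They are unchanged by rescaling or reflecting $M_k$.

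**Lemma 1.** $\kappa_1<0$.

*Proof.* We compute the classical deformation of Costa's surface to first order. Consider the torus
$$y^2=P(t)=t(t^2-\sigma t-1),$$
with roots $t_1>t_2=0>t_3$. Put $\omega=dt/y$ and $\Delta=t_1-t_3$. Take Weierstrass data
$$\mathfrak g=\rho\,t(t-\mu)/y,\qquad dh=(t-\mu)\,dt/P,$$
with $\sigma,\mu$ small and real, and $\rho>0$. The ends are at $t=t_m$, and $\sigma=\mu=0$ gives Costa's data. The coordinates are
$$x_3=\sum_m c_m\log|t-t_m|,\quad c_m=\frac{t_m-\mu}{P'(t_m)},\qquad x_1+ix_2=\frac12\Big(\overline{\int dh/\mathfrak g}-\int\mathfrak g\,dh\Big).$$

*Periods.* Differentiating $y/(t-t_m)$ shows that, modulo exact forms,
$$\omega/(t-t_m)\equiv(t-t_m)\,\omega/P'(t_m). \tag{3}$$
Hence $dh/\mathfrak g\equiv-t\omega/\rho$ and $\mathfrak g\,dh\equiv\rho\Delta^{-2}(A+Bt)\omega$, where
$$A=2(1+\sigma\mu-\mu^2),\qquad B=\sigma-4\mu-\sigma\mu^2 .$$
Let $I_+$ and $I_-$ be the ratios $\int t\omega/\int\omega$ over $[0,t_1]$ and $[t_3,0]$. The form $\omega$ is imaginary on the first interval and real on the second. So the period conditions are
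$$\rho^2\Delta^{-2}(A+BI_\pm)=\pm I_\pm. \tag{4}$$

At $\sigma=0$ we have $I_\pm=\pm I$, where $I$ is the mean of $t$ for the weight $(t-t^3)^{-1/2}$ on $(0,1)$. The mean of $t^2$ is the ratio of beta integrals $\mathrm B(\frac54,\frac12)/\mathrm B(\frac14,\frac12)=\frac13$. Therefore $I^2<\frac13$.

By (3), at $\sigma=0$ we have $\partial_\sigma\omega\equiv t\omega/4$ and $\partial_\sigma(t\omega)\equiv\omega/4$. Thus $I_\pm'(0)=(1-I^2)/4$. The implicit function theorem now solves (4), with
$$\rho^2=2I+O(\sigma^2),\qquad \mu=\frac{3I^2-1}{8I^2}\,\sigma+O(\sigma^2).$$

*Heights.* At the $m$-th end, $r\sim K_m|t-t_m|^{-1/2}$. Here $K_2=1/\rho$, and $K_m=\rho(t_m-\mu)^2\Delta^{-1}|P'(t_m)|^{-1/2}$ for $m=1,3$. So
$$a_m=-2c_m,\qquad b_m=2c_m\log K_m+\sum_{l\ne m}c_l\log|t_m-t_l|.$$
Put $\Lambda=\log(\rho/2\sqrt2)$. Up to $O(\sigma^2)$,
$$a=(-1+\mu,-2\mu,1+\mu),\qquad \log K_{1,3}=\Lambda\pm(\tfrac34\sigma-2\mu),$$
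$$b_1+b_3=-2\mu\Lambda-\mu\log2+\tfrac32\sigma-4\mu,\qquad b_2=-2\mu\log\rho+\tfrac12\sigma.$$
At $\sigma=0$, $\eta=(b_1-b_3)/(a_1-a_3)=\frac12\log2-\Lambda$. By (2), $b_1+b_3-2b_2=6\mu(\eta+\kappa_1)$ to first order. This gives
$$\kappa_1=\frac23\Big(\log\frac I{2\sqrt2}-1-\frac{I^2}{1-3I^2}\Big)<0.\qquad\square$$

**Normalization.** On the top end of $M_k$, the functions $1,\partial_1u_1,\partial_2u_1,\partial_\vartheta u_1$ are linearly independent on every open set, by unique continuation. Here $\vartheta$ is the polar angle. Choose $Z^1,Z^2,Z^3\in C_c^\infty(\{2R<r<3R\})$ dual to the last three functions.

For $a$ near $e$, let $M_k(a)$ be the nearby surface with growth $a$, positioned so that
$$b=h_k(a),\qquad \int Z^\iota u_1\,dx\ \text{ is independent of }a\quad(\iota=1,2,3). \tag{5}$$
The implicit function theorem allows this, smoothly in $a$.

**Lemma 2.** *Let $v$ be a function on $M_k(a)$ supported in $\{r\le R'\}$, with $R'\ge2$ and $(1+r)^2|(\Delta+|A|^2)v|\le\epsilon$. Then $v$ differs from a bounded Jacobi field by at most $C\epsilon\log^2R'$, uniformly for $a$ near $e$.*

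*Proof.* On the conformal compactification, the operator becomes $\Delta+|\nabla N|^2$, where $N$ is the Gauss map. These operators vary continuously with $a$. Their kernels have dimension exactly four, by (b) and upper semicontinuity. So their Green kernels, on the complement of the kernel, are uniformly bounded by $C(1+|\log\operatorname{dist}|)$.

Let $\mathsf d\asymp(1+r)^{-1}$ be the distance to the punctures. The transformed right-hand side is bounded by $C\epsilon\,\mathsf d^{-2}$ and supported in $\{\mathsf d\ge c/R'\}$. Integrating against the Green kernel gives the claim. $\square$

## 3. Balanced chains

Let $\mathbb T=\mathbb R^2/(\sqrt2\pi\mathbb Z)^2$. Near the Clifford torus we use coordinates
$$(x,z)\mapsto\big(\sin(\tfrac\pi4+z)e^{i\sqrt2x_1},\ \cos(\tfrac\pi4+z)e^{i\sqrt2x_2}\big).$$
The metric is
$$(1+\sin2z)\,dx_1^2+(1-\sin2z)\,dx_2^2+dz^2. \tag{6}$$
The Jacobi operator of $\mathbb T=\{z=0\}$ is $J=\Delta+4$. Its kernel $\mathcal K$ is spanned by the sines and cosines of $\sqrt2(x_1\pm x_2)$. It consists of normal components of Killing fields.

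Let $G\perp\mathcal K$ solve $JG=2\pi\delta_0$ modulo $\mathcal K$. It is even, and near $0$ it equals $(1+r^2G_1)\log r+G_2$ with $G_1,G_2$ smooth. We write $G(0):=G_2(0)$.

Let $\Gamma$ be the closed geodesic $\gamma(s)=s(1,3)/\sqrt{10}$ of $\mathbb T$. Its length is $\ell=2\sqrt5\pi$, and its complement is a strip of width $d=\pi/\sqrt5<\pi/2$. In coordinates $(s,y)$ along and across $\Gamma$, the lattice is generated by $(\ell,0)$ and $(3\ell/10,d)$.

The elements of $\mathcal K$ have $s$-frequencies $2\pi\nu/\ell$ with $\nu=\pm2,\pm4$. So $\varphi=\ell^{-1}\int G(\cdot-\gamma(s))\,ds$ satisfies $J\varphi=(2\pi/\ell)\delta_\Gamma$. It follows that
$$\varphi=\lambda\,\frac{\cos(2y-d)}{\cos d}\ \ge\ \lambda\quad(0\le y\le d),\qquad \lambda:=\frac{\pi\cot d}{2\ell}>0.$$
Integration by parts gives, for $\psi\in H^1(\mathbb T)$,
$$\int_{\mathbb T}\big(|\nabla\psi|^2-4|\psi|^2\big)+\frac{2\pi}{\ell\lambda}\int_\Gamma|\psi|^2=\int_{\mathbb T}\varphi^2|\nabla(\psi/\varphi)|^2. \tag{7}$$

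Fix a word satisfying (1). Write $h_j=h_{k_j}$, and denote averages over $j$ by bars. Set
$$s_j=j\ell/n,\qquad P_j=\gamma(s_j),\qquad L=\sum_jG(P_j)-\bar\eta,\qquad \tau=\exp(-L).$$
Then $L/n\to\lambda$, so $\tau$ is exponentially small. It will be the size of the necks.

For distinct $p_j\in\mathbb T$, vectors $a_j\in E$ near $e$, and $\zeta\in\mathcal K\otimes E$, define
$$U=\sum_lG(\cdot-p_l)\,a_l+\zeta,$$
$$\begin{aligned}
\mathsf M_j&=\sum_lG(p_j-p_l)a_l+\zeta(p_j)-La_j-h_j(a_j),\\
\mathsf B_j&=\sum_{l\ne j}(a_j\cdot a_l)\nabla G(p_j-p_l)+\nabla(a_j\cdot\zeta)(p_j),\\
\mathsf K(\psi)&=\sum_l\psi(p_l)a_l\qquad(\psi\in\mathcal K).
\end{aligned}$$
If $\mathsf K=0$, then $JU=2\pi\sum a_l\delta_{p_l}$ and $\sum\mathsf B_j=0$. The equation $\mathsf M_j=0$ says that the three graphs of $\tau U$ match the ends of $\tau M_{k_j}(a_j)$ at $p_j$. The vector $\mathsf B_j$ will be the force on that neck.

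**Proposition 3.** *For large $n$, the system $\mathsf M=\mathsf B=\mathsf K=0$ has a solution $(p^*,a,\zeta)$ with*
$$a_j=e+o(1),\quad \zeta=O(1),\quad p_j^*=P_j+O(1/n),\quad p^*_{j+1}-p^*_j=P_1+o(1/n).$$
*At this solution, each of the following has an inverse of norm $\lesssim1$:*

- *(i) the linearization of $(\mathsf M,\mathsf K)$ in $(a,\zeta)$;*
- *(ii) the linearization of $(\mathsf M,\mathsf B-\bar{\mathsf B},\mathsf K)$ in $(a,p,\zeta)$, for variations of $p$ with mean zero.*

*Proof.* Write $a_j=\alpha+x_j$, $p_j=P_j+q_j$ and $\zeta=n\xi$, with $\bar x=\bar q=0$. Give sequences the norm $\|x\|^2=n^{-1}\sum|x_j|^2$. For $Y=(x,q,\xi)$ put
$$\|Y\|=\|x\|+\|n(q_{\cdot+1}-q_\cdot)\|+|\xi|.$$
For $\alpha$ in a small fixed neighbourhood of $e$, we first solve
$$\Phi(\alpha,Y):=n^{-1}(\mathsf M-\bar{\mathsf M},\ \mathsf B-\bar{\mathsf B},\ \mathsf K)=0 .$$
Only the terms $h_j$ contribute to $\Phi(\alpha,0)$. So $\Phi(\alpha,0)$ and $\partial_\alpha\Phi(\alpha,0)$ are $O(1/n)$.

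*Step 1: the linearization at $Y=0$.* Drop the terms $h_j$, which contribute $O(1/n)$. What remains commutes with the cyclic shift. Consider the Fourier mode $e^{i\omega s_j}$, where $\omega=2\pi\nu/\ell=\nu/\sqrt5$ and $0<|\nu|\le n/2$. At $\alpha=e$, the first two components of the linearization are
$$(g_0-L/n)x-(g_1\cdot q)e+\xi(0),\qquad (e\cdot x)g_1+g_2q+\nabla(e\cdot\xi)(0), \tag{8}$$
where
$$g_0=\frac1n\sum_lG(P_l)e^{-i\omega s_l},\quad g_1=\frac1n\sum_{l\ne0}\nabla G(P_l)e^{-i\omega s_l},\quad g_2=\frac1n\sum_{l\ne0}\nabla^2G(P_l)(1-e^{-i\omega s_l}).$$
The unknown $\xi$ and the equation $\mathsf K$ occur only for $\nu=\pm2,\pm4$.

*High modes.* For $|s|\le\ell/2$, in the frame $(\partial_s,\partial_y)$,
$$\nabla G(\gamma(s))=\big(\tfrac\pi\ell\cot\tfrac{\pi s}\ell,\,0\big)+O(1),$$
$$\nabla^2G(\gamma(s))=\tfrac{\pi^2}{\ell^2}\csc^2\tfrac{\pi s}\ell\ \operatorname{diag}(-1,1)+O(1+|\log|s||).$$
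For $0<\nu<n$ we have the identities
$$\sum_{l=1}^{n-1}\cot\tfrac{\pi l}n\,\sin\tfrac{2\pi\nu l}n=n-2\nu,\qquad \sum_{l=1}^{n-1}\csc^2\tfrac{\pi l}n\,\big(1-\cos\tfrac{2\pi\nu l}n\big)=2\nu(n-\nu).$$
They give
$$g_1=O(1),\qquad g_2=\tfrac{2\pi^2}{\ell^2}|\nu|\big(1-\tfrac{|\nu|}n\big)\operatorname{diag}(-1,1)+O(1).$$
Summation by parts on $|s_l|\ge1/|\nu|$ gives $g_0=O(\log(2|\nu|)/|\nu|)$.

On this mode, $\|Y\|\asymp|x|+|\nu||q|$. In the variables $(x,|\nu|q)$, (8) is therefore uniformly bounded. For $|\nu|\ge\nu_0$ it is a small perturbation of a block triangular matrix with uniformly invertible diagonal blocks.

*Low modes.* For fixed $\nu\ne0$, the sums $g_0,g_1,g_2$ converge to the corresponding principal value integrals. It suffices to show that the limiting square system has trivial kernel. It splits into an $e$-part and an $f$-part.

Let $(x,q,\xi)$ be in the kernel of the $e$-part, so that $x$ and $\xi$ are now scalar. Set
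$$\psi=\frac1\ell\int_0^\ell(xG-q\cdot\nabla G)(\cdot-\gamma(s))\,e^{i\omega s}\,ds+\xi=:F(y)e^{i\omega s}.$$
Then $F(y+d)=e^{-3\pi i\nu/5}F(y)$. The equation $\mathsf K$ gives
$$J\psi=\tfrac{2\pi}\ell\big((x-i\omega q^s)\delta(y)-q^y\delta'(y)\big)e^{i\omega s}.$$
So $F''=\sigma^2F$ on $(0,d)$, where $\sigma^2=\nu^2/5-4$. The jumps at $y=0$ are
$$[F]=-4\lambda\tan d\;q^y,\qquad [F']=\tfrac{2\pi}\ell(x-i\omega q^s).$$
Let $\langle\cdot\rangle$ denote the mean of the two one-sided limits at $y=0$. By the jump relations for logarithmic potentials, such means equal principal values. Thus (8) becomes $\langle F\rangle=\lambda x$ and $\langle\nabla\psi\rangle+\langle\nabla^2\varphi\rangle q=0$ at $s=0$. That is,
$$\langle F\rangle=\lambda x,\qquad i\omega\langle F\rangle=0,\qquad \langle F'\rangle=4\lambda q^y.$$
Hence $x=0$ and $F(0\pm)=\mp2\lambda\tan d\;q^y$. Since $\sinh\sigma d\neq0$, these values determine $F$. The last equation then reads
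$$(D_\nu-2\cot d)\,q^y=0,\qquad D_\nu=\sigma\,\frac{\cosh\sigma d+\cos(3\pi\nu/5)}{\sinh\sigma d}.$$
Now $2\cot d\approx0.335$, whereas
$$D_{\pm1}\approx-6.11,\quad D_{\pm2}\approx-4.92,\quad D_{\pm3}\approx0.54,\quad D_{\pm4}\approx0.58 .$$
For $|\nu|\ge5$ we have $\sigma\ge1$, so $D_\nu\ge\tanh(d/2)>0.6$. Therefore $q^y=0$. It follows in turn that $F=0$, $q^s=0$ and $\xi=0$.

For the $f$-part, define $\psi$ in the same way with $q=0$. It is continuous and satisfies $J\psi=\frac{2\pi}{\ell\lambda}\psi\,\delta_\Gamma$. By (7) it is a multiple of $\varphi$. Since $\nu\ne0$ it vanishes, and then so do $x$ and $\xi$.

Thus $D_Y\Phi(e,0)$ is uniformly invertible. The bounds on $g_0,g_1,g_2$ also bound $\partial_\alpha D_Y\Phi(\alpha,0)$. So $D_Y\Phi(\alpha,0)$ is uniformly invertible for $\alpha$ near $e$. The argument for the $f$-part gives the same conclusion when $q$ and $\mathsf B$ are omitted.

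*Step 2: nonlinear terms.* For $\|Y\|\le n^{-3/4}$ we claim that
$$\|D_Y^2\Phi\|+\|\partial_\alpha D_Y^2\Phi\|\le C\sqrt n\log n, \tag{9}$$
and that the same holds for $\bar{\mathsf M}/n$ in place of $\Phi$.

Indeed, $\operatorname{dist}(p_j,p_{j+l})\ge c|l|/n$ for $|l|\le n/2$. So the second derivative of each sum involving $G$, after division by $n$, is bounded by finitely many terms $\sum_{l\ne0}C|l|^{-1}|v_{j,l}||v'_{j,l}|$. Here $v$ and $v'$ are formed from the two variations, and each is one of
$$x_j,\qquad x_{j+l},\qquad \tfrac nl(q_{j+l}-q_j).$$
For fixed $l$, each of these sequences has norm at most $\|Y\|$ and supremum at most $\sqrt n\|Y\|$. Summing over $l$ gives (9) for these terms. The remaining terms are local and contribute $O(\sqrt n)$.

The contraction principle now gives a solution $Y(\alpha)=O(1/n)$ of $\Phi=0$. At this solution $\partial_\alpha\Phi=O(1/n)$, so $Y'(\alpha)=O(1/n)$.

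*Step 3: the mean equation.* By the choice of $L$,
$$\bar{\mathsf M}(\alpha,0)=\bar\eta\,\alpha-\bar h(\alpha).$$
Apart from the terms $h_j$, the functional $D_Y\bar{\mathsf M}(\alpha,0)$ is shift invariant. That part vanishes because $Y$ has no zero mode. So this functional and its $\alpha$-derivative are $O(1)$.

By (9), at $Y=Y(\alpha)$ we have $D_Y\bar{\mathsf M}=O(\sqrt n\log n)$. Also $\bar{\mathsf M}$ and $\partial_\alpha\bar{\mathsf M}$ differ by $o(1)$ from their values at $Y=0$. Hence
$$\bar{\mathsf M}(\alpha,Y(\alpha))=\bar\eta\,\alpha-\bar h(\alpha)+o(1)\quad\text{in }C^1.$$
By (2), the main term vanishes at $e$ and has derivative $\operatorname{diag}(1,-\bar\kappa)$ there. By (1) we obtain a zero $\alpha=e+o(1)$. The asymptotics in the statement follow from $\|Y\|=O(1/n)$.

In both (i) and (ii), the block belonging to the nonzero modes is uniformly invertible. Its Schur complement is
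$$\operatorname{diag}(1,-\bar\kappa)+o(1)+O(\sqrt n\log n)\,O(1/n),$$
which is also uniformly invertible. This proves (i) and (ii). $\square$

By (i) and the implicit function theorem, $\mathsf M=\mathsf K=0$ determines $a(p)$ and $\zeta(p)$ for $|p-p^*|\le n^{-C}$. Their first and second derivatives are $\lesssim1$, and (i) persists.

Write $h_j=\nabla\Psi_j$, which is possible because $Dh_j$ is symmetric. Then $\mathsf M,\mathsf B,\mathsf K$ are the partial derivatives of
$$\tfrac12\sum_{j,l}G(p_j-p_l)\,a_j\cdot a_l+\sum_j\big(\zeta(p_j)\cdot a_j-\tfrac L2|a_j|^2-\Psi_j(a_j)\big).$$
So $\mathsf B(p):=\mathsf B(p,a(p),\zeta(p))$ is the gradient of a translation invariant function.

From now on fix $p_1=p_1^*$, and let $q=(p_j-p_j^*)_{j\ge2}$ range over $|q|<3\tau^{1/4}$. By (ii),
$$(\mathsf B_j)_{j\ge2}=Hq+O^*(\tau^{1/2}),\qquad H\text{ symmetric},\quad\|H^{-1}\|\lesssim1. \tag{10}$$

## 4. Gluing modulo a finite-dimensional space

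### The approximate surface

Let $\theta\in(\mathbb R/2\pi\mathbb Z)^n$, and let $r$ be the distance in $\mathbb T$ to the nearest $p_j$. In the coordinates $(x,z)$, define $S_0=S_0(q,\theta)$ as follows.

- Over $\{r\le\tau^{1/2}\}$ near $p_j$, take $\tau M_{k_j}(a_j)$, rotated by $\theta_j$ and translated by $(p_j,0)$.
- Over $\{r\ge2\tau^{1/2}\}$, take the graphs of the three components of $\tau U$.
- In between, interpolate with a cutoff.

Because $\mathsf M_j=0$, the interpolated functions differ by $O^*(\tau r+\tau^2/r)=O^*(\tau^{3/2})$.

Outside the cores, $S_0$ consists of three graphical *sheets*. For $r\ge\tau^{1/2}$, comparison with a Riemann sum gives
$$U=(n\varphi+\log r)\,e+o(n),\qquad n\varphi+\log r\ge n\lambda-L/2\ge n\lambda/3.$$
So consecutive sheets are at least $c\tau$ apart everywhere, and $S_0$ is embedded and connected. Its Euler characteristic is $-3n+\sum_j(-1-2k_j)$. Its genus is therefore $1+\sum_j(k_j+2)$.

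On each model surface choose a transverse vector field $X$ and a smooth positive measure $d\mu$, depending smoothly on $a$. Require $X=\pm\partial_z$ and $d\mu=dx$ on the ends. After scaling and extension, these define $X$ and $d\mu$ on $S_0$.

For a function $w$ on $S_0$, let $S_w$ be obtained by adding $wX$ in coordinates. On the sheets we identify $w$ with its vertical displacements $(w_1,w_2,w_3)$. Define $\mathcal H$ by
$$\delta\operatorname{Area}(S_w)=-\int\mathcal H(w)\,\delta w\,d\mu,$$
and write $\mathcal H(w)=\mathcal H(0)+\mathcal Lw+Q(w)$, with $\mathcal L$ the linearization.

Put $\varrho=\max(\tau,r)$. Let $\|\cdot\|_k$ be the supremum of the scale-invariant $C^{k,1/2}$ norms on balls of radius $c\varrho$. The surface has bounded geometry at scale $\varrho\ge\tau$. So for $\|w\|_2,\|w'\|_2\le c\tau$,
$$\|\varrho^2(Q(w)-Q(w'))\|_0\le C\tau^{-1}(\|w\|_2+\|w'\|_2)\,\|w-w'\|_2. \tag{11}$$

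By (6), a graph has area density
$$\cos2u\,\Big(1+\frac{(\partial_1u)^2}{1+\sin2u}+\frac{(\partial_2u)^2}{1-\sin2u}\Big)^{1/2}=1+\tfrac12|\nabla u|^2-2u^2+O\big((|u|+|\nabla u|)^3\big). \tag{12}$$
Its Euler–Lagrange operator differs from $Ju$ by
$$O\big(|u|^3+|u||\nabla^2u|+|\nabla u|^2(1+|\nabla^2u|)\big),$$
and from the Euclidean operator by $O(|u|+|u||\nabla^2u|+|\nabla u|^2)$. On the sheets, $|\nabla^ku|\lesssim\tau\varrho^{-k}$. On the rescaled cores, the ambient metric is Euclidean up to $O(\tau)$. Including the interpolation error, we obtain
$$\|\varrho^2\mathcal H(0)\|_0\lesssim\tau^{3/2}. \tag{13}$$
Let $\mathcal L_j$ be the Euclidean linearized operator of the $j$-th model. In the same way, as operators with scale-invariant coefficients,
$$\varrho^2(\mathcal L-J)=O^*(\tau+\tau^2/\varrho^2)\ \text{ on the sheets},\qquad \varrho^2(\mathcal L-\mathcal L_j)=O^*(\tau)\ \text{ on }\{r\le\tau^{1/2}\}. \tag{14}$$

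### The linear problem

Fix a nonzero smooth $\chi\ge0$ on $\mathbb T$, supported away from $\Gamma$. Let $\mathcal Z$ be the space of functions
$$Z=\sum_{j,\iota}c_j^\iota Z_j^\iota+\chi c_0\mathbf 1,\qquad c_j\in\mathbb R^3,\quad c_0\in\mathcal K.$$
Here $Z_j^\iota(x)=\tau^{-2}Z^\iota(\mathrm{Rot}_{-\theta_j}(x-p_j)/\tau)$ is placed on the top sheet, using the functions $Z^\iota$ chosen for $M_{k_j}$.

**Lemma 4.** *For every $F\in C^{0,1/2}(S_0)$ there are unique $w\perp\mathcal Z$ and $Z\in\mathcal Z$ with $\mathcal Lw=F+Z$. Moreover $\|w\|_2+|c|\lesssim\|\varrho^2F\|_0$.*

*Proof.* The problem is Fredholm of index zero, so it suffices to prove the estimate. Put
$$\epsilon=\|\varrho^2F\|_0+\tau^{1/4}\|w\|_2 .$$
We show that $\|w\|_2+|c|\lesssim\epsilon$. The last term of $\epsilon$ can then be absorbed.

*Step 1: the annuli.* On $\tau^{3/4}\le r\le\tau^{1/4}$, (14) gives $r^2\Delta w_m=O^*(\epsilon)$. Conformally, this annulus is a cylinder of length $L/2\lesssim1$. Subtract the solution with zero boundary values, which is $O^*(\epsilon)$. The remainder is harmonic. Its nonconstant Fourier modes decay by a factor $\tau^{1/4}$ from the ends to the middle. So there are $A_j,B_j\in\mathbb R^3$ with
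$$w=A_j\log r+B_j+O^*(\epsilon)\qquad\text{on }\tfrac14\tau^{1/2}\le r\le4\tau^{1/2}, \tag{15}$$
in the scale-invariant $C^2$ norm.

*Step 2: relations from the necks.* Let $V$ be a Jacobi field of the $j$-th model with expansion $A'\log(r/\tau)+B'+O(\tau/r)$. Green's formula on $\{r\le\tau^{1/2}\}$, with (14) and (15), gives
$$\sum_\iota c_j^\iota\int Z_j^\iota V=2\pi\big(A_j\cdot B'-A'\cdot(B_j-LA_j)\big)+O^*(\epsilon).$$
Horizontal translations and the rotation have $A'=B'=0$. They give $c_j=O^*(\epsilon)$. Vertical translation gives $A_j\cdot\mathbf 1=O^*(\epsilon)$. Varying $a$ produces any $A'\in E$, with $B'=Dh_j(a_j)A'$. Since $Dh_j$ is symmetric,
$$\Pi B_j=(L+Dh_j(a_j))\,\Pi A_j+O^*(\epsilon). \tag{16}$$

*Step 3: the sheets.* Define $W:\mathbb T\setminus\{p_j\}\to\mathbb R^3$ to be $w$ for $r\ge2\tau^{1/2}$ and $A_j\log r+B_j$ for $r\le\tau^{1/2}$, interpolating in between. By (14) and (15),
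$$JW=2\pi\sum_jA_j\delta_{p_j}+\chi c_0\mathbf 1+F',$$
where
$$\sup_x\int\big(1+|\log\operatorname{dist}(x,x')|\big)\,|F'(x')|\,dx'\lesssim\epsilon.$$
Pairing with $c_0\mathbf 1$ gives $c_0=O^*(\epsilon)$. Pairing with a fixed basis of $\mathcal K$ then gives $\sum_j\psi(p_j)A_j=O^*(\epsilon)$ for each basis element $\psi$. For some $\zeta'\in\mathcal K\otimes\mathbb R^3$ we therefore have, uniformly,
$$W=\sum_lG(\cdot-p_l)A_l+\zeta'+O^*(\epsilon).$$
Comparing regular parts at $p_j$ gives
$$B_j=\sum_lG(p_j-p_l)A_l+\zeta'(p_j)+O^*(\epsilon).$$
With (16), this says that $(\Pi A,\Pi\zeta')$ solves the linearization of $\mathsf M=\mathsf K=0$ up to $O^*(\epsilon)$. By Proposition 3(i), $A$ and $\Pi\zeta'$ are $O^*(\epsilon)$. The condition $w\perp\chi\mathcal K\mathbf 1$ controls the remaining component of $\zeta'$. Hence $A_j,B_j=O^*(\epsilon)$, and $w=O^*(\epsilon)$ on $\{r\ge\frac14\tau^{1/2}\}$.

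*Step 4: inside the necks.* Cut $w$ off between $r=\frac12\tau^{1/2}$ and $r=\tau^{1/2}$. The result $\hat w$ satisfies $\varrho^2\mathcal L_j\hat w=O^*(\epsilon)$. Apply Lemma 2 to its normal component on the rescaled model. This shows that $\hat w$ is within $O^*(\epsilon)$ of a bounded Jacobi field.

Both $\hat w$ and the three horizontal motions vanish at the punctures. So the coefficient of vertical translation is $O^*(\epsilon)$. The conditions $w\perp Z_j^\iota$ control the other three coefficients.

Thus $\sup|w|+|c|\lesssim\epsilon$, and Schauder estimates finish the proof. $\square$

By (11), (13) and Lemma 4, the contraction principle applies on the ball $\|w\|_2\le\tau^{5/4}$. It gives a unique $w\perp\mathcal Z$ in this ball with
$$\mathcal H(w)=Z\in\mathcal Z,\qquad\text{and}\qquad\|w\|_2\lesssim\tau^{3/2}. \tag{17}$$
By the implicit function theorem and elliptic regularity, $S(q,\theta):=S_w$ is a smooth family of smooth surfaces. They are embedded because $\|w\|_2=o(\tau)$. Their area is $6\pi^2+o(1)$.

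## 5. Removing the obstruction

Let $\mathcal A(q,\theta)$ be the area of $S(q,\theta)$, and let $u=(u_1,u_2,u_3)$ be the heights of its sheets. Put $Z^{(j)}=\sum_\iota c_j^\iota Z_j^\iota$. By (17), any variation of this surface changes area at the rate
$$-\sum_j\int Z^{(j)}\dot u_1\,dx-\int\chi c_0\,(\mathbf 1\cdot\dot u)\,dx. \tag{18}$$

The integrals $\int Z_j^\iota u_1$ and $\int\chi\psi\,(\mathbf 1\cdot u)$, for $\psi\in\mathcal K$, are independent of $(q,\theta)$. This follows from (5), from $U\in E$, and from $w\perp\mathcal Z$. Differentiating these integrals and using (18) gives
$$v\cdot\nabla_{p_j}\mathcal A=\int Z^{(j)}\partial_vu_1,\qquad \partial_{\theta_j}\mathcal A=\int Z^{(j)}\partial_\vartheta u_1. \tag{19}$$
Here $v\in\mathbb R^2$, and $\vartheta$ is the polar angle about $p_j$.

**Lemma 5.** *At a critical point of $\mathcal A$, the surface $S(q,\theta)$ is minimal.*

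*Proof.* The matrix pairing the $Z_j^\iota$ with $\partial_1u_1,\partial_2u_1,\tau^{-1}\partial_\vartheta u_1$ is uniformly invertible. This follows from the choice of the $Z^\iota$ and from (17). So (19) gives $c_j=0$ for $j\ge2$, and also $\int Z^{(1)}\partial_\vartheta u_1=0$.

Expression (18) vanishes for every Killing field. The two translations in $x$ therefore give $|c_1|\lesssim\tau|c_0|$. Next take a Killing field of size $O(|c_0|)$ whose normal component on $\mathbb T$ is $c_0$. It gives $3\int\chi c_0^2=o(|c_0|^2)$. Hence $c_0=0$ and $c_1=0$. $\square$

**Lemma 6.** $\nabla_{p_j}\mathcal A=2\pi\tau^2\,\mathsf B_j+O^*(\tau^{5/2})$.

*Proof.* Let $\phi$ be a cutoff supported in the disc of radius $1/n$ about $p_j$, equal to $1$ on the disc of half that radius. By (18) and (19), $v\cdot\nabla_{p_j}\mathcal A$ is the first variation of area along $\phi v$. The density (12) does not depend explicitly on $x$, so only the support of $\nabla\phi$ contributes. There $u=\tau U+O^*(\tau^{3/2})$ in $C^1$. Thus
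$$v\cdot\nabla_{p_j}\mathcal A=\tau^2\int T(v,\nabla\phi)\,dx+O^*(\tau^{5/2}),$$
where
$$T=\big(\tfrac12|\nabla U|^2-2|U|^2\big)\mathrm{Id}-\sum_m dU_m\otimes dU_m .$$
Away from the poles, $T$ is divergence free because $JU=0$. The integral therefore equals $-\lim_{r\to0}\oint T(v,\partial_r)$.

Near $p_j$ we have $U=a_j\log r+b+\Xi(x-p_j)+O(r^2|\log r|)$, with $\Xi$ linear and $a_j\cdot\Xi(v)=\mathsf B_j\cdot v$. The two terms of $T$ contribute $\pi\,\mathsf B_j\cdot v$ and $-3\pi\,\mathsf B_j\cdot v$ to the circle integral. This proves the lemma. $\square$

We do not need to know how $\mathcal A$ depends on the angles. A critical point comes from Ważewski's retraction argument. By (10) and Lemma 6,
$$(2\pi\tau^2)^{-1}\nabla_q\mathcal A=Hq+O^*(\tau^{1/2}).$$
Split $q=q^++q^-$ into the positive and negative spectral subspaces of $H$, and let
$$D=\{|q^+|\le\tau^{1/4},\ |q^-|\le\tau^{1/4}\}\times(\mathbb R/2\pi\mathbb Z)^n.$$
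Consider the upward gradient flow of $\mathcal A$ in $D$. Since $\|H^{-1}\|\lesssim1$, the quantity $|q^+|$ strictly increases where it equals $\tau^{1/4}$. Likewise $|q^-|$ strictly decreases where it equals $\tau^{1/4}$.

Suppose every orbit starting in the ball $\{q^-=0,\ \theta=0\}\subset D$ left $D$. The $q^+$-component of the exit point would then be a continuous retraction of that ball onto its boundary, which is impossible. So some orbit stays in the compact set $D$ forever, and it accumulates at a critical point.

By Lemma 5, this critical point gives an embedded minimal surface $S(\mathbf k)$. This proves Theorem B(1).

## 6. The first eigenspace

The coordinate functions have eigenvalue $2$. So for Theorem B(2) it suffices to exclude a sequence of surfaces $S=S(\mathbf k)$, with $n\to\infty$, and functions $v$ such that
$$\int_Sv^2=1,\qquad\int_S|\nabla v|^2\le3,\qquad v\perp\text{constants and coordinate functions}.$$

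Restrict $v$ to the three sheets over $\{r\ge n^{-2}\}$, and extend harmonically across the discs. These extensions are bounded in $H^1(\mathbb T;\mathbb R^3)$. A subsequence converges to some $V$, weakly in $H^1$ and strongly in $L^2(\mathbb T)$ and $L^2(\Gamma)$.

Let $N_j$ be the part of $S$ over the disc of radius $n^{-2}$ about $p_j$. Put $\mathcal E_j=\int_{N_j}|\nabla v|^2$. Let $v_j\in\mathbb R^3$ be the means of $v$ over the three boundary circles of $N_j$.

The vector $v_j$ differs from the mean of the extension over the arc $[P_j,P_{j+1}]$ by at most $C\sqrt{\log n}$ times the $L^2$ norm of its gradient on the disc of radius $C/n$ about $p_j$. These discs have bounded overlap. Hence
$$\frac1n\sum_j|v_j|^2=O(1),\qquad \frac1n\sum_j|\Pi v_j|^2\to\frac1\ell\int_\Gamma|\Pi V|^2.$$

Poincaré's inequality on the core and on dyadic annuli gives
$$\int_{N_j}v^2\le Cn^{-4}(|v_j|^2+L\mathcal E_j).$$
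So no $L^2$ mass is lost in the necks. Therefore $\int|V|^2=1$, and $\mathbf 1\cdot V$ is orthogonal to the constants and the coordinate functions on $\mathbb T$.

Let $v_j'$ be the circle means at $r=n\tau$. On the three annuli $n\tau\le r\le n^{-2}$, the metric is Euclidean up to a factor $1+o(1)$. So
$$|v_j-v_j'|^2\le(1+o(1))\,\frac L{2\pi}\,\mathcal E_j .$$
The core connects the three sheets, so Poincaré's inequality also gives $|\Pi v_j'|^2\le C(\log n)\mathcal E_j$. Thus $\mathcal E_j\ge(1-o(1))\frac{2\pi}L|\Pi v_j|^2$. Since $L/n\to\lambda$, we conclude that
$$3\ge\int_{\mathbb T}|\nabla V|^2+\frac{2\pi}{\ell\lambda}\int_\Gamma|\Pi V|^2.$$

By (7), the component $\Pi V$ contributes at least $4\int|\Pi V|^2$. The distinct eigenvalues of $\mathbb T$ begin $0,2,4$, and the coordinates span the eigenspace for $2$. So the component along $\mathbf 1$ also contributes at least four times its squared norm. This gives $3\ge4$, a contradiction. $\square$

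## 7. Isometries and counting

*Proof of Theorem B(3) and B(4).* The words $\mathbf k$ and $\mathbf k'$ have the same $n$ and $\tau$. An isometry $S(\mathbf k)\to S(\mathbf k')$ preserves first eigenspaces. By B(2), it is the restriction of a linear map $O$ of $\mathbb R^4$.

The quadratic form $|Ox|^2-|x|^2$ vanishes on $S(\mathbf k)$. Each great circle normal to $\mathbb T$ at a point away from the necks meets the three sheets in three pairwise non-proportional points. So the form vanishes on all these circles, and hence identically. Thus $O$ is orthogonal.

The $j$-th core has genus $k_j$ and lies in a ball of radius $C\tau$. If such a ball misses all cores of $S(\mathbf k')$, it meets that surface in planar domains. If it meets the $l$-th core, the intersection has genus at most $k_l'$. Applying this to $O$ and $O^{-1}$ gives a permutation $\varpi$ of $\mathbb Z_n$ with
$$|Op_j-p'_{\varpi(j)}|\le C\tau,\qquad k'_{\varpi(j)}=k_j .$$
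By Proposition 3, consecutive points are at distance $(1+o(1))\ell/n$. All other pairs are at distance at least $(2-o(1))\ell/n$. So $\varpi$ preserves adjacency and is dihedral. This proves (3).

Under the hypothesis of (4), every isometry of $S(\mathbf k)$ has $\varpi=\mathrm{id}$. The points $p_j$ become dense in $\Gamma$, and $\Gamma$ spans $\mathbb R^4$. So the whole isometry group lies within $o(1)$ of the identity. The orthogonal group has no small subgroups, so the isometry group is trivial. $\square$

*Proof of Theorem A.* For a probability vector $\pi=(\pi_k)$, put
$$\mathsf h=-\sum_k\pi_k\log\pi_k,\qquad \mathsf m=\sum_k(k+2)\pi_k .$$
The numbers $\beta^{-k-2}$, $k\ge1$, sum to $1$ and give $\mathsf h/\mathsf m=\log\beta$. Truncate at a large $K\ge2$ and renormalize, so that $\mathsf h/\mathsf m>\log(\beta-\varepsilon)$. Since $\kappa_1\neq0$ by Lemma 1, a small further change makes $\sum\pi_k\kappa_k\ne0$, with all $\pi_k>0$.

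For each large $g$, choose integers $n_k=\pi_kg/\mathsf m+O(1)$ with $\sum_k(k+2)n_k=g-1$. This is possible by adjusting $n_1$ and $n_2$, because $3$ and $4$ are coprime. Let $n=\sum n_k$.

Every word with these letter counts satisfies (1) with a fixed $\delta$, and gives a surface of genus $g$. By Stirling's formula there are $\exp(n\mathsf h+O(\log n))$ such words. A nontrivial dihedral symmetry has at most two fixed positions, and its other orbits have a common size of at least two. So at most $\exp(n\mathsf h/2+O(\log n))$ of the words have such a symmetry.

Discard those words, and keep one word from each remaining dihedral orbit. By Theorem B we obtain
$$\exp\big(g\,\mathsf h/\mathsf m-O(\log g)\big)\ \ge\ (\beta-\varepsilon)^g$$
pairwise non-isometric surfaces with all the stated properties. $\square$

This paper does not decide whether $\mathcal M_g$ is finite, or whether $\lambda_1=2$ holds for every embedded minimal surface.
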